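\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\MC}{\mathcal{C}}
\newcommand{\ME}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\MS}{\mathcal{S}}
\newcommand{\MU}{\mathcal{U}}
\newcommand{\MZ}{\mathcal{Z}}
\newcommand{\ii}{\textup{i}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Capture components beyond bounded type]{Capture components of cubic Siegel polynomials\\ beyond bounded type}
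\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\theta$ be a Diophantine number. We prove that every capture component of the family $f_a(z)=e^{2\pi\ii\theta}z+az^2+z^3$, $a\in\C$, is a Jordan domain, and that none is a quasi-disk unless $\theta$ has bounded type. For an arbitrary Brjuno number $\theta$, we prove that a capture component is a Jordan domain if and only if the Siegel disk of $e^{2\pi\ii\theta}z+z^2$ is one. We establish the latter property for all Diophantine $\theta$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

A basic question about a one-dimensional family of polynomials is whether its bounded stable components are Jordan domains. We study it for cubic polynomials having a fixed point with a prescribed irrationally indifferent multiplier.

Let $\theta=[0;\mathsf a_1,\mathsf a_2,\dots]$ be irrational, with convergents $p_n/q_n$. It is of \emph{bounded type} if $\sup\mathsf a_n<\infty$, \emph{Diophantine} if $q_{n+1}\leqslant Cq_n^\tau$ for some $C,\tau$ and all $n$, and \emph{Brjuno} if $\sum q_n^{-1}\log q_{n+1}<\infty$. Each class is contained in the next. The first has measure zero and the second has full measure. Put $\lambda=e^{2\pi\ii\theta}$ and
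\[
\MS(\theta):=\{f_a(z)=\lambda z+az^2+z^3:a\in\C\},\qquad Q_\theta(z):=\lambda z+z^2 .
\]
When $\theta$ is Brjuno, these maps have Siegel disks $\Delta(f_a)$ and $\Delta(Q_\theta)$ centered at $0$. For other irrational $\theta$ they have none at $0$ \cite{DLZ26}. A \emph{capture component} is a connected component of the set of $a$ for which some critical orbit of $f_a$ enters $\Delta(f_a)$.

Zakeri \cite{Zak99} introduced these components for all Brjuno $\theta$. For bounded type $\theta$, Wang and F.~Yang \cite{WY23} proved that they are Jordan domains; see also J.~Yang and R.~Zhang \cite{YZ24}. Fu and Su \cite{FS26} recently showed, again for bounded type and with marked critical points, that they are all quasi-disks. The parabolic case is due to R.~Zhang \cite{Zha24}. For other $\theta$, the copies of the Julia set of $Q_\theta$ found in $\MS(\theta)$ by Buff and Henriksen \cite{BH01} account for only some of the capture components.

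Douady and Sullivan asked whether $\Delta(Q_\theta)$ is always a Jordan domain. This is known for bounded type \cite{Dou87}, when $\log\mathsf a_n=O(\sqrt n)$ \cite{PZ04}, and for Brjuno numbers of \emph{high type}, meaning that all $\mathsf a_n$ exceed a certain absolute constant \cite{Che25}, \cite{SY25}. Lim has announced a proof for all Brjuno numbers \cite[\S1.4.2]{Lim26}. To our knowledge it has not appeared, and we do not use it.

\subsection{Main results}

\begin{mainthm}
If $\theta$ is Diophantine, or is a Brjuno number of high type, then every capture component of $\MS(\theta)$ is a Jordan domain.
\end{mainthm}

This comes from two independent theorems. The first covers every rotation number for which capture components exist.

\begin{thm}\label{thm:transfer}
Let $\theta$ be a Brjuno number and $\MC$ a capture component of $\MS(\theta)$.
\begin{enumerate}
\item There is a nonconstant locally quasi-regular map $\Phi$, defined on a domain containing $\MC$ and all but finitely many points of $\partial\MC$, such that $\MC$ is a component of $\Phi^{-1}(\Delta(Q_\theta))$.
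\item $\MC$ is a Jordan domain if and only if $\Delta(Q_\theta)$ is a Jordan domain.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:quadratic}
If $\theta$ is Diophantine, then $\Delta(Q_\theta)$ is a Jordan domain whose boundary contains the critical point.
\end{thm}

The assertion about the critical point is due to Herman \cite{Her85}. We also find that the theorem of Fu and Su extends to no other Diophantine number.

\begin{cor}\label{cor:geometry}
Let $\MC$ be a capture component of $\MS(\theta)$.
\begin{enumerate}
\item If $\theta$ is Diophantine and not of bounded type, then no subarc of $\partial\MC$ is a quasi-arc.
\item For every Brjuno number $\theta$, the boundary $\partial\MC$ has zero area.
\end{enumerate}
\end{cor}

We do not prove the Main Theorem for all Brjuno numbers. By Theorem \ref{thm:transfer}(b), that statement is equivalent to a positive answer to the question of Douady and Sullivan for quadratic polynomials, so it will follow from the result announced by Lim.

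Our proofs rely on two preprints, by Dudko, Luo and R.~Zhang \cite{DLZ26} and by Dudko and Lyubich \cite{DL22}. What we use from them is stated as Theorems \ref{thm:DLZ} and \ref{thm:DL}.

\subsection{Organization of the paper}

The bounds of \cite{DLZ26} concern only limits of polynomials whose Siegel boundary contains all critical points. In \S\ref{sec:Zakeri} we use Beurling's estimate in the parameter plane to control the Siegel disks of all nearby maps. The maximum principle was used for related reductions in \cite{Zha12} and \cite{BCR26}.

In \S\ref{sec:transfer} we construct a holomorphic motion of the quadratic Siegel disk and prove Theorem \ref{thm:transfer}. The passage from the motion to the parameter plane follows \cite{DH85}, \cite{Shi98} and \cite{WY23}.

In \S\ref{sec:Dioph} we prove Theorem \ref{thm:quadratic} by a capacity estimate, and deduce the Main Theorem. Corollary \ref{cor:geometry} is proved in \S\ref{sec:quasi}.

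\medskip
\noindent\textbf{Notations.}
We write $\D(z,r)$ for a Euclidean disk, $\D=\D(0,1)$ and $\ee(x)=e^{2\pi\ii x}$. A compact set in $\C$ is \emph{full} if its complement is connected. An irrational number is \emph{eventually golden} if all but finitely many of its partial quotients equal $1$. Throughout, $\theta$ is a Brjuno number. We put $f_{\vartheta,a}(z)=\ee(\vartheta)z+az^2+z^3$, $\Delta_{\vartheta,a}=\Delta(f_{\vartheta,a})$ and $\Delta_a=\Delta(f_a)$.

\section{Siegel disks near the Zakeri set}\label{sec:Zakeri}

\subsection{Preliminaries}

The filled Julia set of $f_{\vartheta,a}$ lies in $\overline\D(0,|a|+2)$. The connectedness locus $\MM$ of $\MS(\theta)$ is compact, and it is full by the maximum principle. We use freely Fatou's theorem that the boundary of a Siegel disk lies in the closure of the critical orbits.

Zakeri works with a parameter $c$ related to ours by $a^2=\frac34\ee(\vartheta)(c+c^{-1}+2)$. In the $a$-plane his results read as follows.

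\begin{thm}[\cite{Zak99}]\label{thm:Zakeri}
\leavevmode
\begin{enumerate}
\item Every capture component $\MC$ of $\MS(\theta)$ is a component of the interior of $\MM$. In particular the Julia set moves holomorphically over $\MC$, and the least $\ell\geqslant1$ such that $f_a^{\circ\ell}$ sends a critical point into $\Delta_a$ is the same for all $a\in\MC$.
\item Let $\vartheta$ be of bounded type. Then $\partial\Delta_{\vartheta,a}$ is a quasi-circle through a critical point, and it depends continuously on $a$ in the Hausdorff metric. The set $Z(\vartheta)$ of those $a$ for which it contains both critical points is a Jordan arc containing $0$ and $\pm\sqrt{3\ee(\vartheta)}$. Off $Z(\vartheta)$, the unique critical point on $\partial\Delta_{\vartheta,a}$ depends holomorphically on $a$.
\end{enumerate}
\end{thm}

We call $\ell$ the \emph{level} of $\MC$. The \emph{Zakeri set} $\MZ$ of $\MS(\theta)$ consists of all limits of sequences $b_k\in Z(\vartheta_k)$, where the $\vartheta_k$ are eventually golden and $\vartheta_k\to\theta$. It is a compact subset of $\MM$ containing $0$. A \emph{hedgehog} of $f_a$ is a full nondegenerate continuum containing $0$ which $f_a$ maps homeomorphically onto itself.

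\begin{thm}[{\cite[\S1.4]{DLZ26}}]\label{thm:DLZ}
For every $a\in\MZ$, the map $f_a$ has a unique hedgehog $H_a$ with a critical point on its boundary. If the $\vartheta_k\to\theta$ are eventually golden, $b_k\in Z(\vartheta_k)$ and $b_k\to a$, then every Hausdorff limit of the sets $\overline\Delta_{\vartheta_k,b_k}$ equals $H_a$. In particular, $H_a$ contains both critical points.
\end{thm}

The next two lemmas are standard.

\begin{lem}\label{lem:Jordan}
A component $V$ of the interior of a full compact set $X$ is simply connected. If $\partial V$ is locally connected, then $V$ is a Jordan domain.
\end{lem}

\begin{proof}
The inside of any Jordan curve in $X$ lies in the interior of $X$, which gives the first claim. If $\partial V$ is locally connected, a Riemann map $\D\to V$ extends continuously to $\overline\D$. Suppose the images of two radii land at the same point $z$. They form a Jordan curve whose inside meets $V$ and hence lies in $V$. One of the two sectors between the radii is mapped inside this curve, so its circular side is mapped to $z$. This is impossible for a nonconstant holomorphic function.
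\end{proof}

\begin{lem}\label{lem:lower}
Let $P_k\to P$ be polynomials of the same degree, all with Siegel disks centered at $0$. If each $\partial\Delta(P_k)$ contains a critical point, then every Hausdorff limit $L$ of $\overline{\Delta(P_k)}$ contains $\overline{\Delta(P)}$.
\end{lem}

\begin{proof}
The continuum $L$ contains $0$ and a critical point of $P$, so it meets every invariant curve in $\Delta(P)$. Since $P(L)\subset L$ and orbits are dense in these curves, $L$ contains them all.
\end{proof}

\subsection{Upper semicontinuity}

We now compare the Siegel disks of arbitrary nearby maps with the hedgehog.

\begin{prop}\label{prop:upper}
Let $a_j\to a_0\in\MZ$ and $z_j\in\overline\Delta_{a_j}$. Then every limit point of $(z_j)$ belongs to $H_{a_0}$.
\end{prop}

\begin{proof}
Let $p$ be a polynomial with $|p|<1$ on $H_{a_0}$. Since $H_{a_0}$ is full, Runge's theorem reduces the claim to $\limsup|p(z_j)|\leqslant1$. Choose eventually golden $\vartheta_k\to\theta$ with $\dist(a_0,Z(\vartheta_k))\to0$, and put
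\[
u_k(a):=\max\{|p(z)|:z\in\overline\Delta_{\vartheta_k,a}\}.
\]
By Theorem \ref{thm:Zakeri}(b), $u_k$ is continuous in $\C$. Off $Z(\vartheta_k)$ it is the supremum of $|p|$ along the orbit of the critical point on $\partial\Delta_{\vartheta_k,a}$, so it is subharmonic there. By Theorem \ref{thm:DLZ}, there is $\rho\in(0,1)$ such that $u_k<1$ on $Z(\vartheta_k)\cap\overline\D(a_0,2\rho)$ for all large $k$.

Thus $v_k:=\max(u_k-1,0)$ is subharmonic in $\D(a_0,2\rho)$ and vanishes on the part of $Z(\vartheta_k)$ in this disk. It is bounded there by a constant $A$ independent of $k$. The set $Z(\vartheta_k)$ is connected and has diameter greater than $2\rho$. For $|a-a_0|<\rho$, Beurling's projection theorem \cite[Chapter III]{GM05} in $\D(a,\rho)$ gives
\[
v_k(a)\leqslant 2A\big(\dist(a,Z(\vartheta_k))/\rho\big)^{1/2}.
\]
Letting $k\to\infty$ and using Lemma \ref{lem:lower}, we get $|p|\leqslant1+2A(|a-a_0|/\rho)^{1/2}$ on $\overline\Delta_a$. Now take $a=a_j$.
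\end{proof}

Let $\MU$ be the component of $\EC\setminus\MZ$ containing $\infty$.

\begin{lem}\label{lem:finite}
For every capture component $\MC$, the set $\overline\MC\cap\MZ$ is a finite subset of $\partial\MC$, and $\overline\MC\setminus\MZ\subset\MU$.
\end{lem}

\begin{proof}
Let $\ell$ be the level of $\MC$. Take $a_0\in\overline\MC\cap\MZ$ and $a_j\in\MC$ with $a_j\to a_0$. Let $c_j$ be the captured critical point of $f_{a_j}$ and put $z_j=f_{a_j}^{\circ(\ell-1)}(c_j)\notin\Delta_{a_j}$. There is $z_j'\in\Delta_{a_j}$ with $f_{a_j}(z_j')=f_{a_j}(z_j)$. Pass to a subsequence so that $c_j\to c$, $z_j\to z$ and $z_j'\to z'$. Then $z=f_{a_0}^{\circ(\ell-1)}(c)\in H_{a_0}$ by Theorem \ref{thm:DLZ}, and $z'\in H_{a_0}$ by Proposition \ref{prop:upper}. As $f_{a_0}$ is injective on $H_{a_0}$, we have $z=z'$.

If $a_0\in\MC$, we may take $a_j=a_0$, and then $z\ne z'$. So $a_0\in\partial\MC$.

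Suppose $\ell=1$. Then $z_j=c_j$, so all three roots of $f_{a_j}-f_{a_j}(c_j)$ tend to $c$. Hence $c$ is a double critical point and $a_0^2=3\lambda$.

Suppose $\ell\geqslant2$. Since $z_j\ne z_j'$, the point $z$ is critical. Hence $a_0$ is a zero of $\prod_{c,c'}(f_a^{\circ(\ell-1)}(c)-c')$, where $c$ and $c'$ run over the critical points of $f_a$. This product is a polynomial in $a$. It does not vanish outside $\MM$, where one critical point escapes and the other has an infinite bounded orbit. So $\overline\MC\cap\MZ$ is finite.

It follows that $\overline\MC\setminus\MZ$ lies in one component of $\EC\setminus\MZ$, and that this component contains points of $\partial\MC\subset\partial\MM$. It therefore meets the connected set $\EC\setminus\MM$, so it is $\MU$.
\end{proof}

\section{Capture components and the quadratic Siegel disk}\label{sec:transfer}

\subsection{A holomorphic motion}

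Write $Q=Q_\theta$, and let $\omega=-\lambda/2$ be its critical point. For $a\in\EC\setminus\{0\}$ put
\[
g_a(z):=\lambda z+z^2+z^3/a^2 .
\]
Then $g_\infty=Q$, and $g_a(z)=af_a(z/a)$ for finite $a$.

Recall that a holomorphic motion of $X\subset\EC$ is a family of injections $h_a:X\to\EC$, holomorphic in $a$, with $h_a=\mathrm{id}$ at a base point. By S\l odkowski's theorem \cite{Slo91}, a motion over a simply connected hyperbolic domain extends to a motion of $\EC$. The extended $h_a$ is $e^d$-quasiconformal, where $d$ is the hyperbolic distance from $a$ to the base point.

\begin{prop}\label{prop:motion}
There is a holomorphic motion $h$ of $\EC$ over $\MU$, with base point $\infty$ and fixing $0$ and $\infty$, such that for all $a\in\MU$:
\begin{enumerate}
\item $h_a(\omega)$ is a critical point of $g_a$, and $h_a$ conjugates $Q$ to $g_a$ on a compact forward invariant set containing $\omega$ and $\Delta(Q)$;
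\item $h_a(\Delta(Q))=\Delta(g_a)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose eventually golden $\vartheta_k\to\theta$. Define $g_{k,a}$ like $g_a$, with $\lambda_k=\ee(\vartheta_k)$ in place of $\lambda$, and put $D_{k,a}=\Delta(g_{k,a})$.

If $|a|\geqslant10$, then $|g_{k,a}|>3$ on the circle $|z|=3$. No invariant curve in $\overline\D(0,3)$ can touch this circle, so $D_{k,a}\subset\D(0,3)$. For such finite $a$ the sum of the critical points is $-2a^2/3$, so they are not both in $\overline\D(0,3)$. Hence $Z(\vartheta_k)\subset\D(0,10)$. The critical point $w_k(a)\in\partial D_{k,a}$ is therefore holomorphic on the simply connected domain $\Omega_k=\EC\setminus Z(\vartheta_k)$, with $w_k(\infty)=-\lambda_k/2$. Every compact subset of $\MU$ lies in $\Omega_k$ for large $k$.

For $a\in\Omega_k$, let $\Psi_{k,a}:\overline\D\to\overline D_{k,a}$ be the linearizing homeomorphism with $\Psi_{k,a}(1)=w_k(a)$. For $a=\infty$ it exists by \cite{Dou87}. The functions $\Psi_{k,a}(\lambda_k^n)=g_{k,a}^{\circ n}(w_k(a))$ are holomorphic in $a$ and locally uniformly bounded. By Vitali's theorem, $\Psi_{k,a}(\zeta)$ is holomorphic in $a$ for every $\zeta\in\partial\D$. By Cauchy's formula the same holds for $\zeta\in\D$. So $h_{k,a}=\Psi_{k,a}\circ\Psi_{k,\infty}^{-1}$ is a holomorphic motion of $\overline D_{k,\infty}$ over $\Omega_k$ which conjugates the dynamics. Extend it to a motion of $\EC$ fixing $\infty$.

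For $a$ in a compact subset of $\MU$ and large $k$, the maps $h_{k,a}$ are uniformly quasiconformal. They fix $0$ and $\infty$, and send $-\lambda_k/2$ to $w_k(a)$, which stays in a compact subset of $\C\setminus\{0\}$. Along a subsequence, they therefore converge locally uniformly on $\MU\times\EC$ to a holomorphic motion $h$, and $\overline D_{k,\infty}$ converges to a compact set $L$. Then $\overline D_{k,a}\to h_a(L)$ and $g_a\circ h_a=h_a\circ Q$ on $L$. By Lemma \ref{lem:lower}, $\Delta(Q)\subset L$ and $\Delta(g_a)\subset h_a(L)$. This gives (a).

The set $h_a(\Delta(Q))$ is a bounded $g_a$-invariant domain containing $0$, so it lies in $\Delta(g_a)$. In the same way $h_a^{-1}(\Delta(g_a))\subset\Delta(Q)$. This gives (b).
\end{proof}

\subsection{Boundaries of capture components}

We use the following known fact; see \cite[Chapter IV]{DH85}, \cite[Lemma 3.2]{Shi98} and \cite[Lemma 4.1]{WY23}. If $h$ is a holomorphic motion of $\EC$ over a domain and $x$ is a holomorphic function there, then $a\mapsto h_a^{-1}(x(a))$ is constant or locally quasi-regular. In the second case it is open and discrete, and it is a local quasiconformal homeomorphism off a discrete set of branch points.

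\begin{proof}[Proof of Theorem \ref{thm:transfer}]
(a) The second critical point of $g_a$ is $c(a)=-2a^2/3-h_a(\omega)$. With $\ell$ the level of $\MC$, define
\[
\Phi(a):=h_a^{-1}\big(g_a^{\circ\ell}(c(a))\big),\qquad a\in\MU\setminus\{\infty\}.
\]
By Lemma \ref{lem:finite}, this domain contains $\MC$ and all but finitely many points of $\partial\MC$. By Proposition \ref{prop:motion}, the orbit of $h_a(\omega)$ is bounded and avoids $\Delta(g_a)$. So the captured critical point on $\MC$ is $c(a)$, and $\Phi(\MC)\subset\Delta(Q)$. Outside $\MM$ the point $c(a)$ escapes, so $\Phi$ is not constant. Every point of $\Phi^{-1}(\Delta(Q))$ is a capture parameter. Hence $\MC$ is a component of this open set, and $\Phi(\partial\MC\setminus\MZ)\subset\partial\Delta(Q)$.

(b) Suppose that $\Delta(Q)$ is a Jordan domain, and let $a_0\in\partial\MC\setminus\MZ$. By the Schoenflies theorem, there is a topological chart centered at $\Phi(a_0)$ in which $\Delta(Q)$ is the upper half-plane. By Sto\"ilow's theorem, there is a chart centered at $a_0$ in which $\Phi$ then becomes $s\mapsto s^m$. Near $a_0$ the set $\Phi^{-1}(\Delta(Q))$ consists of $m$ sectors, and $\MC$ is the union of some of them. So $\partial\MC$ is a finite union of radii near $a_0$.

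By Lemma \ref{lem:Jordan}, $\partial\MC$ is a continuum. We have shown that it is connected im kleinen outside a finite set. The set where a continuum fails to be connected im kleinen is empty or contains a nondegenerate continuum \cite[Theorem 5.12]{Nad92}. So $\partial\MC$ is locally connected, and $\MC$ is a Jordan domain by Lemma \ref{lem:Jordan}.

Conversely, suppose that $\MC$ is a Jordan domain. Choose a point of $\partial\MC\setminus\MZ$ which is not a branch point of $\Phi$. Near it choose a Jordan domain $V\subset\MC$, bounded by a crosscut $\gamma$ of $\MC$ and an arc of $\partial\MC$, such that $\Phi$ is injective on $\overline V$. Then $\Phi(\gamma)$ is a crosscut of $\Delta(Q)$ with distinct endpoints, and the Jordan domain $\Phi(V)$ is a component of $\Delta(Q)\setminus\Phi(\gamma)$.

Let $\psi:\D\to\Delta(Q)$ be a linearizing map. Then $\psi^{-1}(\Phi(\gamma))$ is a crosscut of $\D$ with distinct endpoints \cite[Proposition 2.14]{Pom92}. By Carath\'eodory's theorem, $\psi$ extends continuously to the open arc of $\partial\D$ bordering $\psi^{-1}(\Phi(V))$. Since $\psi(\lambda\zeta)=Q(\psi(\zeta))$, it extends continuously to all rotates of this arc by powers of $\lambda$, and these cover $\partial\D$. Lemma \ref{lem:Jordan}, applied to the filled Julia set of $Q$, shows that $\Delta(Q)$ is a Jordan domain.
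\end{proof}

\section{Diophantine capture components are Jordan domains}\label{sec:Dioph}

In this section $\theta$ is Diophantine. We approximate it by
\[
\vartheta=\theta_k:=[0;\mathsf a_1,\dots,\mathsf a_k,1,1,\dots],
\]
with $k$ large. All constants, including those implied by $\lesssim$ and $\asymp$, depend on $\theta$ but not on $k$. Now $p_n/q_n$ denotes the convergents of $\vartheta$, and $\beta_n=|q_n\vartheta-p_n|$. From $1/(2q_{n+1})<\beta_n<1/q_{n+1}$ and the Diophantine condition, there is $\tau>1$ such that
\begin{equation}\label{equ:beta}
\beta_{n+1}\geqslant\beta_n^\tau\quad\text{and}\quad\beta_n>2\beta_{n+2}\qquad\text{for all }n\geqslant1.
\end{equation}

Write $P=Q_\vartheta$ and $\Delta=\Delta(P)$, which is a quasi-disk with the critical point on its boundary \cite{Dou87}. Let $\psi_k:\overline\D\to\overline\Delta$ be the linearizing homeomorphism sending $1$ to the critical point. Let $\chi:\EC\setminus\D\to\EC\setminus\Delta$ be an exterior Riemann map fixing $\infty$. Define an increasing homeomorphism $\eta:\R\to\R$ by
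\[
\psi_k(\ee(x))=\chi(\ee(\eta(x))),\qquad \eta(x+1)=\eta(x)+1.
\]
For an interval $I\subset\R$, let $|I|$ be its length and $\|I\|:=|\eta(I)|$ its \emph{outer length}. We identify an interval shorter than $1$ with the arc $\psi_k(\ee(I))$, so that $\|I\|$ is its harmonic measure seen from $\infty$.

\subsection{Bounds on outer lengths}

\begin{thm}[{\cite[Theorem 1.1]{DL22}}]\label{thm:DL}
There is an absolute constant $K_0$ such that the following holds for every bounded type $\vartheta$. Let $I^-,I,I^+$ be consecutive arcs of length $\beta_n<1/3$. Then the family of curves in $\EC\setminus\Delta$ joining $I$ to $\partial\Delta\setminus(I^-\cup I\cup I^+)$ has extremal width at most $K_0$.
\end{thm}

The next three lemmas are analogues of the real bounds and of Yoccoz's lemma for critical circle maps \cite{dFdM99}. Related estimates appear in \cite{DL22} and \cite{DLL26}. We derive what we need from Theorem \ref{thm:DL} alone.

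\begin{lem}\label{lem:adjacent}
If $|J|\geqslant1/2$, then $\|J\|\gtrsim1$. There is a constant $K$ such that $\|I'\|\leqslant K\|I\|$ for any two adjacent intervals $I,I'$ of length $\beta_n$, $n\geqslant4$.
\end{lem}

\begin{proof}
The map $P:\EC\setminus P^{-1}(\overline\Delta)\to\EC\setminus\overline\Delta$ has degree two and is invariant under the symmetry about the critical point. Its domain lies in $\EC\setminus\overline\Delta$. Comparing harmonic measures gives $\|J+\vartheta\|\leqslant2\|J\|$ for every arc $J$. If $|J|\geqslant1/2$, a bounded number of the arcs $J+j\vartheta$, $j=0,1,\dots$, cover the circle. The first claim follows.

For $n\geqslant4$ we have $\beta_n<1/8$, so the arc $J$ complementary to $I^-\cup I\cup I^+$ has $\|J\|\gtrsim1$. If $\|I^\pm\|/\min(\|I\|,\|J\|)$ were small, the circular arcs around $I^\pm$ in the coordinate $\chi^{-1}$ would form a wide family joining $I$ to $J$. So Theorem \ref{thm:DL} gives $\|I^\pm\|\gtrsim\|I\|$.
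\end{proof}

Consequently, two intervals with lengths in $[\beta_n,2\beta_n]$ at distance $O(\beta_n)$ have comparable outer lengths. We use this without further comment.

Fix $n\geqslant5$, and put $q=q_n$ and $\delta=q_n\vartheta-p_n=\pm\beta_n$. A \emph{cell} is any interval of length $\beta_n$. The set $X=\{j\vartheta:1\leqslant j\leqslant q\}+\Z$ corresponds to the critical values of $P^{\circ q}$. A \emph{gap} is a component of $\R\setminus X$. Its length is $\beta_{n-1}$ or $\beta_{n-1}+\beta_n$. Define $F,G:\R\to\R$ by $F(\eta(x))=\eta(x+\delta)$ and $G=F^{-1}$.

Let $\HH$ be the lower half-plane, and consider the universal covering $E=\chi\circ\ee:\HH\to\C\setminus\overline\Delta$. The map $P^{\circ q}:\C\setminus P^{-q}(\overline\Delta)\to\C\setminus\overline\Delta$ is an unbranched covering between punctured disks. It lifts to a conformal isomorphism
\[
\widetilde F:W\to\HH,\qquad W:=E^{-1}\big(\C\setminus P^{-q}(\overline\Delta)\big)\subset\HH.
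\]
Let $T$ be a gap. Then $P^{\circ q}$ is locally conformal along the arc $T-\delta$. So $W$ contains a half-neighborhood of each point of $\eta(T-\delta)$, and on this interval $\widetilde F$ has boundary values $F+m_T$ for some integer $m_T$. Hence
\[
G_T(z):=\widetilde F^{-1}(z+m_T)
\]
extends by reflection to a univalent map on $\C\setminus(\R\setminus\eta(T))$, equal to $G$ on $\eta(T)$.

\begin{lem}\label{lem:ends}
If $\xi$ is an endpoint of a gap $T$, then $\|I\|\asymp\|T\|$ for every cell $I$ at distance $O(\beta_n)$ from $\xi$.
\end{lem}

\begin{proof}
Only the lower bound needs proof. Let $T_-$ and $T_+$ be the gaps to the left and right of $\xi$. Put $v=\eta(\xi)$ and $R=\frac12\min\|T_\pm\|\asymp\|T\|$.

The point $E(G(v))$ is critical for $P^{\circ q}$, so it lies on the boundary of a component of $P^{-q}(\Delta)$ other than $\Delta$. Thus $W$ contains no half-neighborhood of $G(v)$. It follows that $m_{T_-}\ne m_{T_+}$, since otherwise $G_{T_-}=G_{T_+}$ would extend univalently across $v$. As $R\leqslant1/2$, the slit disks
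\[
A_-=\D(v,R)\setminus[v,v+R),\qquad A_+=\D(v,R)\setminus(v-R,v]
\]
therefore have disjoint images under $G_{T_-}$ and $G_{T_+}$, respectively.

The conformal radius of $A_\pm$ at $v\pm\rho$ is $4\rho(R-\rho)/(R+\rho)$, which is at least $3\rho$ for $\rho\leqslant R/8$. Put $\rho_\pm(\sigma)=|F(G(v)\pm\sigma)-v|$. By Lavrentiev's inequality \cite[Chapter IV]{Gol69}, the product of the conformal radii of two disjoint simply connected domains at points $z_1,z_2$ is at most $|z_1-z_2|^2$. Taking the points $G(v)\pm\sigma$, we obtain
\[
\frac{3\rho_-}{\rho_-'}\cdot\frac{3\rho_+}{\rho_+'}\leqslant4\sigma^2,
\qquad\text{and hence}\qquad
\frac{\sigma\rho_-'}{\rho_-}+\frac{\sigma\rho_+'}{\rho_+}\geqslant3 .
\]
So $\sigma^{-3}\rho_-\rho_+$ is nondecreasing as long as $\rho_\pm\leqslant R/8$.

Let $d$ be the larger outer length of the two cells with endpoint $\xi-\delta$. By Lemma \ref{lem:adjacent}, translating an interval of length at least $\beta_n$ by $\delta$ changes its outer length by a factor at most $K+1$. Hence
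\[
\sigma/(K+1)\leqslant\rho_\pm(\sigma)\leqslant(K+1)\sigma\qquad\text{for }\sigma\geqslant d.
\]
Put $\sigma_1=R/(8K+8)$. If $d<\sigma_1$, monotonicity gives $(K+1)^{-2}/d\leqslant(K+1)^2/\sigma_1$. In every case $d\gtrsim R$, which proves the lemma.
\end{proof}

\begin{lem}\label{lem:power}
There is a constant $\kappa$ such that $\|J\|\lesssim(|J|/|I|)^\kappa\|I\|$ whenever $I\subset J$, $|J|<\beta_4$ and $|I|=\beta_m$ for some $m$.
\end{lem}

\begin{proof}
Keep $n\geqslant5$ fixed. Let $T$ be a gap, $L=\|T\|$, and let $T^0$ be $T$ with one cell removed at each end. By Lemma \ref{lem:ends}, there is a constant $\varepsilon>0$ such that $\eta(T^0)$ is at distance at least $2\varepsilon L$ from the ends of $\eta(T)$. The univalent map $G_T$ sends $\eta(T)$ onto an interval of length $O(L)$. By Koebe's theorems, $|G''|\lesssim1/L$ on the $\varepsilon L$-neighborhood of $\eta(T^0)$ in $\R$.

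On this neighborhood $D(y):=|G(y)-y|$ is smooth and satisfies $0<D\lesssim L$. For $y\in\eta(T^0)$ and $|s|\leqslant\varepsilon L$ we have
\[
0<D(y+s)\leqslant D(y)+D'(y)s+O(s^2/L).
\]
Taking $|s|\asymp\sqrt{D(y)L}$, with sign opposite to that of $D'(y)$, gives $|D'(y)|\lesssim\sqrt{D(y)/L}$. So if $y$ and $G(y)$ lie in $\eta(T^0)$, then $|\sqrt{D(G(y))}-\sqrt{D(y)}|\lesssim D(y)/\sqrt L$. Since $D(G(y))\asymp D(y)$, adjacent cells $I,I'\subset T^0$ satisfy
\begin{equation}\label{equ:Lipschitz}
\big|\,\|I\|^{-1/2}-\|I'\|^{-1/2}\big|\lesssim L^{-1/2}.
\end{equation}
By Lemma \ref{lem:ends}, this holds for all other adjacent cells too, with $L$ the outer length of a nearby gap.

Suppose that $I\subset J$ is a cell and $|J|\leqslant\beta_{n-1}$. Cover $J$ by $N\leqslant3|J|/\beta_n$ consecutive cells, one of which is $I$. The gaps meeting them have comparable outer lengths $L$, and each of these cells $I'$ has $\|I'\|\lesssim L$. So \eqref{equ:Lipschitz} gives $\|I\|^{-1/2}\lesssim N\|I'\|^{-1/2}$. Summing over $I'$, we get
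\begin{equation}\label{equ:cubic}
\|J\|\lesssim(|J|/\beta_n)^3\|I\|.
\end{equation}

In general, let $n$ be least with $\beta_n\leqslant|J|$, and choose intervals $I=I_m\subset\dots\subset I_n\subset J$ with $|I_i|=\beta_i$. Apply \eqref{equ:cubic} at each level. By \eqref{equ:beta} there are at most $2\log_2(|J|/|I|)+2$ levels, so the product of the constants is absorbed in $\kappa$.
\end{proof}

\subsection{A capacity estimate}

For piecewise linear functions $u,v$ on $\R/\Z$, put
\[
\ME_\eta(u,v):=\iint\log\frac1{|\ee(\eta(x))-\ee(\eta(y))|}\,du(x)\,dv(y),
\]
and define $\ME_{\mathrm{id}}$ in the same way with $\eta$ replaced by the identity. By Fourier expansion, $\ME_{\mathrm{id}}(u,u)/\pi$ and $\ME_\eta(u,u)/\pi$ are the Dirichlet integrals of the harmonic extensions of $u$ to the inside and the outside of $\partial\Delta$, provided the integrals converge absolutely. The following lemma sums a divergent series over scales, in the spirit of Lehto's method for conformal welding; compare \cite{AJKS11}.

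\begin{lem}\label{lem:capacity}
For every integer $M\geqslant2$ there is $t>0$, depending only on $\theta$ and $M$, with the following property. For each $x_0$ there is a piecewise linear function $u$ on $\R/\Z$, equal to $1$ on $[x_0-t,x_0+t]$ and to $0$ off $[x_0-\frac14,x_0+\frac14]$, such that
\[
\ME_{\mathrm{id}}(u,u)+\ME_\eta(u,u)\lesssim1/\log M .
\]
\end{lem}

\begin{proof}
We estimate $\ME_\eta$. The same argument applies to $\ME_{\mathrm{id}}$, since the identity also satisfies Lemmas \ref{lem:adjacent} and \ref{lem:power}.

Fix $n_1$, depending only on $\theta$, such that $\log(1/s)\geqslant e$ and $4s\log(1/s)\leqslant\sqrt s<\beta_4$ for $0<s\leqslant\beta_{n_1}$. Put $b_j=\beta_{n_j}$ and $t_j=b_j\log(1/b_j)$, where $n_{j+1}$ is the least $n$ with $\beta_n\leqslant b_j^{2\tau^2}$. By \eqref{equ:beta},
\begin{equation}\label{equ:scales}
b_{j+1}\geqslant b_j^{2\tau^3},\qquad \log\log(1/b_j)\lesssim j,\qquad 4t_{j+1}\leqslant b_j^{\tau^2}\leqslant\beta_{n_j+2}<t_j/2 .
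\end{equation}
Let $J_j=[x_0-2t_j,x_0+2t_j]$. Let $u_j$ equal $1$ on $[x_0-t_j,x_0+t_j]$, vanish off $J_j$, and be linear in between. The measure $du_j$ has total mass $0$, total variation $2$, and density at most $1/t_j$ in absolute value. The first claim of Lemma \ref{lem:adjacent} gives
\[
|\ee(\eta(x))-\ee(\eta(y))|\asymp|\eta(x)-\eta(y)|\qquad\text{for }x,y\in J_1.
\]

\emph{Diagonal terms.} As $du_j$ has mass $0$, we may add $\log\|J_j\|$ to the kernel. Its absolute value on $J_j\times J_j$ is then $\lesssim1+\log(\|J_j\|/\|[x,y]\|)$. Put $s=|x-y|$. If $s\geqslant b_j$, Lemma \ref{lem:power} bounds this by $O(\log(4t_j/b_j))=O(j)$. If $s<b_j$, then by \eqref{equ:beta} the interval $[x,y]$ contains one of length $\beta_m\geqslant s^\tau$, and Lemma \ref{lem:power} gives the bound $O(\log(1/s))$. Therefore
\[
\ME_\eta(u_j,u_j)\lesssim j+\frac1{t_j}\int_0^{b_j}\log\frac1s\,ds\lesssim j .
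\]

\emph{Off-diagonal terms.} By \eqref{equ:scales}, $J_{j+1}$ lies in the union of the two intervals of length $\beta_{n_j+2}$ with endpoint $x_0$. On each side, one more interval of that length fits before the support of $du_j$. By Lemma \ref{lem:adjacent}, there is a constant $\gamma<1$ with $\|J_{j+1}\|\leqslant\gamma\|J_j\|$, and the distance from $\eta(J_{j+1})$ to $\eta(\operatorname{supp}du_j)$ is $\gtrsim\|J_{j+1}\|$. So for $i>j$ and $y\in\operatorname{supp}du_j$, the kernel oscillates by $O(\|J_i\|/\|J_{j+1}\|)$ as $x$ runs over $J_i$. Since $du_i$ has mass $0$,
\[
|\ME_\eta(u_i,u_j)|\lesssim\gamma^{i-j}.
\]

Put $S=\sum_{j\leqslant M}1/j$, $w_j=1/(jS)$ and $u=\sum_{j\leqslant M}w_ju_j$. Then
\[
\ME_\eta(u,u)\lesssim\sum_j jw_j^2+\sum_{i\ne j}w_iw_j\gamma^{|i-j|}\lesssim\sum_j jw_j^2=\frac1S .
\]
Finally, $u=1$ on $[x_0-t_M,x_0+t_M]$, and \eqref{equ:scales} bounds $t_M$ below in terms of $\theta$ and $M$.
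\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quadratic}]
Regard the function $u$ of Lemma \ref{lem:capacity} as a function on $\partial\Delta$, and extend it harmonically to both sides. The extension $U$ is continuous on $\EC$. It belongs to the Sobolev space $W^{1,2}$, as one sees by straightening the quasi-circle $\partial\Delta$ with a quasiconformal map. Since $\partial\Delta$ has zero area, $\int|\nabla U|^2\lesssim1/\log M$.

The function $U$ equals $1$ on the arc $A$ given by $[x_0-t,x_0+t]$, and $0$ on the arc $B$ given by $[x_0+\frac14,x_0+\frac34]$. Both arcs lie in $\overline\D(0,2)$. The arc $B$ contains two of the first $O(1)$ points of the critical orbit of $Q_{\theta_k}$. As the critical orbit of $Q_\theta$ is infinite, $\operatorname{diam}B\gtrsim1$ for large $k$. The capacity between two continua in $\overline\D(0,2)$ of diameter at least $\varepsilon$ is bounded below in terms of $\varepsilon$. Hence $\operatorname{diam}A\to0$ as $M\to\infty$, uniformly in $x_0$ and $k$.

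The maps $\psi_k$ are thus equicontinuous on $\partial\D$, and so on $\overline\D$. A subsequence converges uniformly to a map $\psi$ with $\psi(0)=0$, $\psi(1)=-\lambda/2$ and $\psi(\lambda\zeta)=Q_\theta(\psi(\zeta))$. By Hurwitz's theorem $\psi$ is univalent in $\D$. So $\psi(\D)$ is a linearization domain with the critical point on its boundary, and it must be all of $\Delta(Q_\theta)$. Its boundary $\psi(\partial\D)$ is locally connected, and Lemma \ref{lem:Jordan} completes the proof.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The Siegel disk $\Delta(Q_\theta)$ is a Jordan domain, by Theorem \ref{thm:quadratic} if $\theta$ is Diophantine, and by \cite{Che25}, \cite{SY25} if $\theta$ is Brjuno of high type. Apply Theorem \ref{thm:transfer}(b).
\end{proof}

\section{Most capture components are not quasi-disks}\label{sec:quasi}

We need two further results. Petersen \cite{Pet04} proved that if the boundary of a polynomial Siegel disk is a quasi-circle through a critical point, then the rotation number has bounded type. Lim \cite[Theorem A]{Lim26} proved that the closure of the critical orbit of $Q_\theta$ has zero area for every $\theta$.

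\begin{proof}[Proof of Corollary \ref{cor:geometry}]
(a) Let $\theta$ be Diophantine, and suppose that $\partial\MC$ contains a quasi-arc. After shrinking the arc, $\Phi$ is a quasiconformal homeomorphism near it. So the Jordan curve $\partial\Delta(Q_\theta)$ contains an open quasi-arc $I$.

On this curve $Q_\theta$ is conjugate to an irrational rotation. The two-sided orbit $(z_n)_{n\in\Z}$ of any point $z_0$ therefore passes through the critical point at most once, and it visits $I$ in both time directions. So $z_n$ is noncritical for all $n\geqslant0$ or for all $n<0$. In either case, an iterate of $Q_\theta$ or a local inverse of one is conformal near $z_0$ and maps a subarc around $z_0$ into $I$. Hence $\partial\Delta(Q_\theta)$ is locally a quasi-arc, and by compactness it is a quasi-circle. It contains the critical point, so $\theta$ has bounded type by Petersen's theorem.

(b) By Lim's theorem, $\partial\Delta(Q_\theta)$ has zero area. Off a countable set, $\Phi$ is a local quasiconformal homeomorphism near $\partial\MC$, and it sends $\partial\MC$ into $\partial\Delta(Q_\theta)$. Such maps and their inverses preserve sets of zero area.
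\end{proof}

\end{document}
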